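\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{xpl}{\medskip\noindent{\bf Example.}}{\hfill$\diamondsuit$\medskip}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}

\begin{document}

\title{Conformally Flat Circle Bundles,\\ Branched Covers, and the\\ Gromov--Lawson--Thurston Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conformal form of the Gromov--Lawson--Thurston conjecture predicts that a conformally flat circle bundle over a closed surface of genus $g\geq 2$ has Euler number $|e|\leq 2g-2$. We show that this is false, and that no linear bound holds: there is a constant $c>0$ such that every circle bundle with $|e|\leq cg^2$ is conformally flat. The proof designs a highly twisted link in a branched M\"obius manifold, and then trades each of its components for a surface group of large genus.
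\end{abstract}

\section{Introduction}

A Riemannian $3$-manifold is called {\em conformally flat} if each point has a neighborhood that is conformal to an open subset of Euclidean space. By Liouville's theorem, the conformal class of such a metric amounts to a {\em M\"obius structure}, meaning an atlas with values in $S^3$ whose transition maps are M\"obius transformations. Deciding which closed $3$-manifolds carry these structures is an old problem, and it is already difficult for circle bundles. We will write $E(g,e)$ for the oriented circle bundle of Euler number $e$ over a closed oriented surface of genus $g$. The trivial bundles are easily dealt with.

\begin{xpl}
In cylindrical coordinates $(s,r,\theta)$, the Euclidean metric is
\begin{equation}\label{model}
ds^2+dr^2+r^2d\theta^2=r^2\left(\frac{ds^2+dr^2}{r^2}+d\theta^2\right).
\end{equation}
The product of a hyperbolic surface with a circle is therefore conformally flat. If the surface is closed and the circle has length $2\pi$, this product is the quotient of $S^3-S^1$ by a Fuchsian group. But the circle could equally well have length $2\pi k$, in which case each fiber winds $k$ times around the limit set.
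\end{xpl}

Non-trivial bundles are another matter. Goldman \cite{goldman} proved that $E(1,e)$ is conformally flat only when $e=0$. In higher genus, examples with $e\neq0$ were discovered by Gromov, Lawson and Thurston \cite{glt}, Kuiper \cite{kuiper}, and Kapovich \cite{kap1}. All of these satisfy
\begin{equation}\label{glt}
|e|\leq 2g-2,
\end{equation}
and the Gromov--Lawson--Thurston conjecture is that this is no accident. The conjecture circulates in two forms. The {\em hyperbolic} form \cite{ac,glt} asserts \eqref{glt} for disk bundles that carry complete hyperbolic metrics. The {\em conformal} form, for which see \cite{ho}, asserts it for all conformally flat circle bundles with $g\geq2$. Luo \cite{luo} realized the range $|e|\leq g-1$, and the largest ratio $|e|/(2g-2)$ that we know of in the literature is the value $3/5$ obtained by Anan'in and Chiovetto \cite{ac}. In the opposite direction, Kapovich \cite{kap2} bounded $|e|$ by a function of $g$ in the hyperbolic setting, and Ho \cite{ho} gave bounds for certain quasi-Fuchsian quotients.

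A M\"obius structure need not be the quotient of a domain in $S^3$, however. Does the local condition of conformal flatness really suffice to force \eqref{glt}? Does it at least force $e/g$ to be bounded? We will see that it does neither.

\begin{main}\label{main1}
There is a constant $c>0$ such that $E(g,e)$ admits a conformally flat metric whenever $g\geq2$ and $|e|\leq cg^2$. In particular, the conformal form of the Gromov--Lawson--Thurston conjecture fails in every sufficiently large genus.
\end{main}

Our strategy comes from work of Bishop and LeBrun \cite{bl} on a different problem. To obtain conformally flat $4$-manifolds with unexpected harmonic forms, they first design a plane curve with the behavior they need, ignoring group invariance. They then approximate it by the limit set of a surface group of large genus, an idea they trace to Sullivan and Thurston \cite{st}, and use the analogue of \eqref{model} to convert the group into a compact manifold. We carry out this program for space curves, keeping count of the genus. The new point is that the approximation step also works for the {\em singular curve of a branched cover}, because the circle in the above example may have length $2\pi k$. One twist of a curve with $k$ sheets around it costs a bounded amount of genus, and yet can change the Euler number by $k-1$.

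The same method shows that large genus can absorb quite arbitrary topology. Let $\Sigma_{h,1}$ denote the compact oriented surface of genus $h$ with one boundary circle. Given a framed knot $K$ in a $3$-manifold, {\em genus-$h$ surgery} on $K$ will mean replacing a tubular neighborhood of $K$ by $\Sigma_{h,1}\times S^1$, with $\partial\Sigma_{h,1}\times\{\mathrm{pt}\}$ glued to the framing curve and $\{\mathrm{pt}\}\times S^1$ glued to the meridian.

\begin{main}\label{main2}
Let $M$ be a closed connected oriented $3$-manifold, and let $K\subset M$ be a framed knot with $[K]=0\in H_1(M,\ZZ_2)$. Then genus-$h$ surgery on $K$ yields a conformally flat manifold for all sufficiently large $h$. In particular, $M\#(\Sigma\times S^1)$ is conformally flat for every closed oriented surface $\Sigma$ of sufficiently large genus.
\end{main}

The last assertion sharpens Hwang's theorem \cite{hwang} that $M\#M'$ is conformally flat for {\em some} closed $3$-manifold $M'$.

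\section{Branched M\"obius Structures and Necklaces}

All $3$-manifolds will be oriented, and all charts will preserve orientation. Diffeomorphisms need only be $C^1$, since homeomorphic $3$-manifolds are smoothly diffeomorphic.

\begin{defn}
Let $L$ be a link in a closed $3$-manifold $M$, and assign an integer $k\geq1$, called the {\em order}, to each component $K$. A {\em branched M\"obius structure} on $(M,L)$ is a M\"obius structure on $M-L$ such that every point of $K$ has a neighborhood $U$ with a map $\pi:U\to S^3$ that is M\"obius off $K$, and is a $k$-fold cyclic cover of an open ball, branched along an unknotted $C^1$ arc $\pi(U\cap K)$.
\end{defn}

We also call such a map $\pi$ a chart. A component of order $1$ is just a knot along which the structure is non-singular. If $\Phi$ is a compactly supported diffeomorphism of $\pi(U)$, then replacing $\pi$ by $\Phi\circ\pi$ gives a new structure on the same pair $(M,L)$. We may therefore isotope the image of $K$ within any chart.

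A curve will be called {\em round} if it is $C^1$ and consists of finitely many circular arcs, with line segments included. Every smooth curve is $C^1$-close to a round one. Parallel transport of normal directions along a curve is conformally invariant, because a conformal change alters the normal connection only by a scalar term. Along a line, the parallel directions are the constant ones.

Suppose that a component $K$ of order $k$ is round in every chart. The normal directions at each point of $K$ then form a circle of length $2\pi k$, and a framing $\lambda$ of $K$ is a homotopy class of fields of such directions. We define the {\em twist}
$$t(K,\lambda)\in\RR$$
to be the total angle, divided by $2\pi k$, through which a parallel field turns relative to $\lambda$ during one circuit of $K$. Angles are measured in the right-handed sense about the direction of travel, so the orientation of $K$ is immaterial. Thus $t(K,\lambda)=0$ exactly when $\lambda$ is represented by a parallel field. Adding a meridian to $\lambda$ changes the twist by $\pm1$.

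A circular arc in $S^3$ lies in a unique closed round ball whose boundary it meets orthogonally at both endpoints. We call this ball the {\em bead} of the arc. More generally, a bead on $K$ is a closed ball in $M$ which a chart exhibits as the $k$-fold cyclic cover of such a bead, branched along its arc, and which meets $L$ only in that arc. A {\em necklace} on $K$ is a cyclic sequence of at least three beads whose arcs subdivide $K$, such that consecutive beads meet only at their point of tangency and the others are disjoint. Any embedded round curve in $S^3$ acquires a necklace when it is cut into sufficiently short arcs of comparable lengths. By cutting one arc in two, we can always replace a bead by two smaller beads inside it.

The number of beads will control the genus, so we need to know the cost of two operations.

\begin{lem}\label{tune}
There is a universal constant $C$ with the following property. If $K$ has order $k$ and carries a necklace, and if $\delta\in\RR$, then $t(K,\lambda)$ can be changed by $\delta$ by altering the structure inside one bead, and replacing that bead by at most $C(1+k|\delta|)$ beads contained in it.
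\end{lem}

\begin{proof}
We first describe a small detour from a straight segment. It begins with three circular arcs, along which the unit tangent traverses a small spherical triangle of area $\alpha$, and it then returns to the segment by a planar S-bend. Parallel transport of normal vectors is Levi-Civita transport along the path traced in $S^2$ by the unit tangent. By Gauss--Bonnet, the detour and its mirror image therefore change the total turning of a parallel field by $\pm\alpha$. Fix a compact family of non-degenerate detours, straight near their ends, with $\alpha$ ranging over some interval $[\alpha_0,2\alpha_0]$. Each carries a chain of boundedly many beads lying between the normal planes at its endpoints.

The number $2\pi k\delta$ is a signed sum of $O(1+k|\delta|)$ elements of $[\alpha_0,2\alpha_0]$. Choose a chart in which the arc of the given bead is a diameter, and place small similar copies of the corresponding detours end to end along the middle of it. The two remaining segments need one bead each.
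\end{proof}

\begin{lem}\label{cheap}
Let $Z\subset\RR^3$ be a solid right circular cylinder, and let $R\subset Z$ be a flat rectangular ribbon that runs from bottom to top, is centered on the axis, and misses the lateral surface. The ribbon obtained by giving $R$ a total of $m$ half-twists, of either handedness, is isotopic in $Z$, relative to its ends, to a ribbon such that
\begin{itemize}
\item its two edges are round, and carry disjoint chains of $O(1+m)$ beads contained in $Z$; and
\item along each edge, a parallel field has total turning zero relative to the ribbon.
\end{itemize}
The implied constant depends only on $Z$ and $R$.
\end{lem}

\begin{proof}
Normalize $Z$ to have height $1$. In its lowest eighth, fix a ribbon $T$ with round edges, flat and vertical near its ends, that makes one half-twist while narrowing to half the width of $R$. By Lemma \ref{tune}, we may assume that the total turning along each edge is zero. Also fix a planar ribbon $T'$ of the same height that widens back to the width of $R$. Equip the edges of each piece with chains of beads lying in $Z$ between its top and bottom planes. Now stack the rescaled pieces
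$$T,\ 2^{-1}T,\ \ldots,\ 2^{1-m}T,\ 2^{1-m}T',\ \ldots,\ 2^{-1}T',\ T'$$
along the axis. Their total height is less than $1/2$, and we finish with a flat piece of $R$, whose edges need only boundedly many beads.
\end{proof}

\section{Constructing Conformally Flat $3$-Manifolds}

We now prove our substitute for the approximation lemma of \cite{bl}. Pairing the spheres of a necklace is the device used in \cite{glt,kuiper}, although the spheres there overlap, while ours are tangent and may be branched. Our treatment of the points of tangency imitates Thurston's completion of an incomplete gluing of ideal polygons \cite[Chapter 3]{thurston}.

\begin{prop}\label{surgery}
Let $(M,L)$ carry a branched M\"obius structure in which the components of $L$ are round and have disjoint necklaces. For each component $K$, let $\lambda_K$ be a framing with $t(K,\lambda_K)=0$, and let $h_K$ be an integer no smaller than the number of beads on $K$. Then the result of genus-$h_K$ surgery on all the $(K,\lambda_K)$ is conformally flat.
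\end{prop}

\begin{proof}
The components can be treated separately, so fix one, of order $k$, and write $\lambda=\lambda_K$ and $h=h_K$. After subdividing, we have $4m$ beads $B_i$, indexed modulo $4m$, with $m<h$. Let $p_i=B_i\cap B_{i+1}$, and let $\nu$ be a parallel field representing $\lambda$.

We first pair the beads. On the $k$-fold cover of $S^3$ branched along the $s$-axis, use coordinates $(s,r,\theta)$ with $\theta\in\RR/2\pi k\ZZ$. Identify each $B_i$ with $\{s\geq0\}\cup\{\infty\}$ in such a way that $p_{i-1}=0$, $p_i=\infty$, and $\nu$ points into the half-plane $\theta=0$. For any $a>0$, the map
$$\iota_a(s,r,\theta)=\left(\frac{-as}{s^2+r^2},\ \frac{ar}{s^2+r^2},\ \theta\right)$$
covers an orientation-preserving M\"obius involution. It exchanges the two sides of $\{s=0\}$, exchanges $0$ and $\infty$, and preserves both the direction of the $s$-axis and the half-plane $\theta=0$. Delete from $M$ the interiors of the beads and the points $p_i$, and glue the boundary of $B_i$ to that of $B_{i+2m}$ by such a map. The M\"obius structure extends across the seams. The gluing leads from the corner at $p_i$ to the corner at $p_{i+2m+1}$. Since $2m+1$ is prime to $4m$, the corners form a single cycle, and so give rise to a single end.

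We next identify this end. Write points of $\RR^3$ as $(s,y)\in\RR\times\RR^2$. In a suitable chart sending $p_i$ to $\infty$, the beads $B_i$ and $B_{i+1}$ become half-spaces $\{s\leq s_0\}$ and $\{s\geq s_1\}$. The corner between them is then the connected $k$-fold cover of the part of the slab $s_0\leq s\leq s_1$ where $|y|$ is large. Continuing this chart across successive seams lays out successive corners in adjacent slabs $s_j\leq s\leq s_{j+1}$. After $4m$ steps we return to the first corner, and the chart has changed by a Euclidean similarity $\psi$. Every gluing carries the tangent direction of $K$ and the direction $\nu$ at one point of tangency to the same data at the next. Hence $\psi$ has trivial orthogonal part, and $\psi(x)=\kappa x+x_0$ for some $\kappa>0$.

The cycle crosses each seam twice, both times passing from the point $0$ of one bead to the point $\infty$ of its partner. Multiplying one parameter $a$ by $u$ therefore multiplies $\kappa$ by $u^{\pm2}$. We may thus arrange that $\kappa>1$, and then move the origin so that $x_0=0$. Since $s_{j+4m}=\kappa s_j>s_j$, the slabs now fill the half-space $s>0$. For small $\varepsilon$, a neighborhood of the end is consequently the quotient of
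$$\{(s,r,\theta)\ |\ 0<s<\varepsilon r,\ \theta\in\RR/2\pi k\ZZ\},\qquad r=|y|,$$
by a lift of $\psi$. The limiting values of $\theta$ as $r\to\infty$ parameterize the normal directions at the points $p_i$, and the gluings preserve $\nu$ in the branched cover itself. We may therefore take $\nu$ to be $\theta=0$ in every slab, and the lift in question is $(s,r,\theta)\mapsto(\kappa s,\kappa r,\theta)$.

By \eqref{model}, the end is conformal to the product of $\RR/2\pi k\ZZ$ with a one-sided hyperbolic collar of a missing closed geodesic $\{s=0\}$ of length $\log\kappa$. Choose a hyperbolic surface $\Sigma'$ of genus $h-m$ whose boundary is a single geodesic of this length. Attaching $\Sigma'\times(\RR/2\pi k\ZZ)$ closes up the end, and the M\"obius structure extends.

It remains to check the topology. The beads, together with the closures of the corner regions $s<\varepsilon r$, form a solid torus with core $K$. Its boundary consists of $8m$ meridional annuli, lying alternately on beads and on cones $s=\varepsilon r$. We have glued the former in opposite pairs, preserving the orientation of the meridians and reversing the longitudinal direction. An outer collar of the solid torus, fibered by meridians compatibly with these gluings, thereby becomes an oriented circle bundle over a surface of genus $m$ with two boundary circles. After the inner boundary has been capped off, we have a circle bundle over $\Sigma_{h,1}$, and hence a copy of $\Sigma_{h,1}\times S^1$. For small $\varepsilon$, the coordinates $\theta$ on the beads and on the end nearly agree where the annuli meet. They therefore patch together into a map $\Sigma_{h,1}\times S^1\to\RR/2\pi k\ZZ$ that has degree one on the fibers and degree zero on $\lambda$. Since the longitude $\partial\Sigma_{h,1}\times\{\mathrm{pt}\}$ is null-homologous, the map has degree zero on it too, so this longitude is $\lambda$.
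\end{proof}

\section{Branched Covers and Band Surgery}

To apply Proposition \ref{surgery}, we need branched structures whose {\em entire} singular set is a prescribed link.

\begin{defn}
Let $W$ be a compact $3$-manifold, and let $k\geq2$. A map $\pi:W\to S^3$ is {\em $k$-simple} if there is a properly embedded $1$-manifold $S\subset W$ such that $\pi$ is an orientation-preserving local diffeomorphism off $S$, is locally a $k$-fold cyclic branched cover along $S$, and embeds $S$. We call $S$ the {\em singular set} and $\pi(S)$ the {\em branch set}.
\end{defn}

Such a map is a finite branched covering over each component of $S^3-\pi(\partial W)$. A {\em band} will mean an embedded rectangle in $W$ that meets $S$ exactly in two opposite sides, called its ends. {\em Band surgery} replaces these two sides by the other two; no compatibility of orientations is required.

\begin{lem}\label{band}
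Let $\pi:W\to S^3$ be $k$-simple, and let $\beta$ be a band that is embedded by $\pi$. Suppose that $\pi(\beta)$ misses $\pi(\partial W)$, and meets $\pi(S)$ only in its ends. Let $O$ be a small neighborhood of $\pi(\beta)$, and let $\widetilde O$ be the component of $\pi^{-1}(O)$ containing $\beta$. Then $\pi$ can be changed inside $\widetilde O$ to a $k$-simple map whose singular set is, up to isotopy in $\widetilde O$, the result of band surgery along $\beta$.

The new branch set is obtained from $\pi(S)$ by adding a circle, and then inserting $2k-1$ half-twists in each of two ribbons whose edges lie on the enlarged branch set. The circle and ribbons lie in $O$, and depend only on $\pi(S)$, $\pi(\beta)$ and $O$.
\end{lem}

\begin{proof}
Let $D\subset\beta$ be the middle third of the band, with its corners rounded. Slit $W$ along $D$, slit $k-1$ copies of $S^3$ along $\pi(D)$, and join the $k$ slits cyclically. This is the $3$-dimensional version of the bubbling of projective structures \cite{gkm}. A sphere slit along a disk is a ball, so we have merely thickened $D$, and the domain is still $W$. The new map is $k$-simple, with singular set $S\cup\partial D$. Let $\beta_1,\beta_2\subset\beta$ be narrow bands joining $\partial D$ to the two ends of $\beta$. Surgery on $S\cup\partial D$ along both of them has the same result as surgery on $S$ along $\beta$, so it suffices to treat $\beta_1$ and then repeat the argument for $\beta_2$.

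A regular neighborhood $Z\subset O$ of $\pi(\beta_1)$ is a ball that meets the branch set in two parallel arcs. The monodromy around each arc is a $k$-cycle. These cycles have exactly one sheet in common. Indeed, of the $k$ lifts of the core of $\pi(\beta_1)$ that issue from $\partial D$, one is the core of $\beta_1$, while the others run in the inserted spheres and end at non-singular points. The component $\widetilde Z$ of $\pi^{-1}(Z)$ containing $\beta_1$ therefore has degree $d=2k-1$.

A pair of $k$-cycles on $d$ letters with one letter in common is unique up to conjugacy, and is the monodromy of the odd polynomial
$$P(z)=\int_0^z(1-u^2)^{k-1}\,du .$$
We can thus identify $\widetilde Z\to Z$ with $P\times\mathrm{id}$, over the product of a large disk with $[0,1]$. Now consider
$$P_\phi(z)=e^{id\phi}P(e^{-i\phi}z),\qquad 0\leq\phi\leq\pi .$$
The first and last members of this family both equal $P$. All its members have the same leading term, so we can cut them off to equal $P$ for large $|z|$ without creating critical points. Letting $\phi$ increase from $0$ to $\pi$ in the interior of $[0,1]$, we obtain a new map $\widetilde Z\to Z$ that agrees with the old one near the boundary. Its singular points $\pm e^{i\phi}$ make one half-twist, while their images $\pm e^{id\phi}P(1)$ make $d$ half-twists. On the other components of $\pi^{-1}(Z)$, which are unbranched, we change nothing.

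Finally, inserting a half-twist in two vertical strands is the same as band surgery along a horizontal band with one suitable half-twist in its middle. Since one strand can be turned over by a diffeomorphism of the ball, we may choose the product coordinates on $Z$ so that $\pi(\beta_1)$ is exactly such a band. This choice does not involve $k$. Because $P$ is an orientation-preserving diffeomorphism near the open interval $(-1,1)$, the band $\beta_1$ has the same half-twist, and our modification performs surgery along it.
\end{proof}

For $k=2$, the insertion of three half-twists is the familiar move of Montesinos \cite{mont2}. Control of the singular set in that case goes back to Hilden, Montesinos and Thickstun \cite{hmt}, who arranged for it to bound a disk.

\begin{proof}[Proof of Theorem \ref{main2}]
By the theorem of Hilden \cite{hilden} and Montesinos \cite{mont1}, $M$ is an irregular $3$-fold cover of $S^3$ branched over a knot, with meridians acting as transpositions. Such a cover is $2$-simple. The pull-back of a frame field on $S^3$ makes one full rotation around a meridian of the singular set $S$. Thus $S$ is dual to $w_2(M)=0$, and is homologous to $K$ modulo $2$.

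Consequently $S$ and $K$ cobound a possibly non-orientable surface in $M\times[0,1]$. Order its critical points so that births come first and deaths last. The birth or death of a split unknot can be effected by a band surgery when another component is present, so $K$ is obtained from $S$ by band surgeries and isotopy. A thin band with generic core satisfies the hypotheses of Lemma \ref{band}. Hence there is a $2$-simple map $M\to S^3$ with singular set $K$.

Compose this map with a diffeomorphism that makes the branch set round, and lift a necklace to $K$. Lemma \ref{tune} makes the twist of the given framing zero, and Proposition \ref{surgery} then applies. The last assertion of the theorem is the case of an unknot with the zero framing.
\end{proof}

\section{Large Euler Numbers}

The exterior of the link $\{\text{two points}\}\times S^1\subset S^2\times S^1$ is a circle bundle over an annulus, and the meridians of both components are fibers. Performing surgeries of genus $h$ and $h'$ on this link therefore produces a circle bundle over a surface of genus $h+h'$. We will give one component a large odd order
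$$k=2q+1\geq3,$$
while leaving the other unbranched, so that it is free to wander among the sheets. All implied constants in this section are independent of $k$.

Choose three points $y_1,y_2,y_3$ on the equator of $S^2$. Slit the sphere along each of the three arcs between them, and insert into each slit $q$ copies of the sphere slit along the same arc. The result is a branched cover $f:S^2\to S^2$ with exactly three singular points $x_1,x_2,x_3$, each of local degree $1+2q=k$, and with $f(x_j)=y_j$. The boundary of the original northern hemisphere contains an arc $a$ from $x_1$ to $x_2$ and an arc $a'$ from $x_2$ to $x_3$, both embedded by $f$.

Set $W=S^2\times[1,2]$, and identify the shell $A=\{1\leq|x|\leq2\}\subset\RR^3$ with $S^2\times[1,2]$ by polar coordinates; we refer to the second coordinate as height. Then $f\times\mathrm{id}:W\to A\subset S^3$ is $k$-simple. Since a dilation identifies the two boundary spheres of $A$, any $k$-simple map that agrees with $f\times\mathrm{id}$ near $\partial W$ defines a branched M\"obius structure on $M=S^2\times S^1$.

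The unbranched component will be built from the following local model. In the ball $V=\{|\xi|\leq4\}\subset\RR^3$, let $J$ be the hairpin formed by the two segments
$$\xi_1=\pm\tfrac12,\qquad \xi_2=0,\qquad \xi_3\leq0,$$
and the semicircle that joins them through $o=(0,0,\frac12)$. The disk $\Delta=V\cap\{\xi_1=0\}$ meets $J$ only at $o$. Let $\sigma\subset\Delta$ be the segment from $(0,0,1)$ to $(0,0,2)$. Fix a closed round path $\gamma$ in the interior of $\Delta-\{o\}$, based at $b=(0,0,-3)$, which
\begin{itemize}
\item makes half a turn about $o$ in the region $|\xi|>2$, and then descends $\sigma$;
\item makes a full turn about $o$ in the region $|\xi|<1$, and then ascends $\sigma$; and
\item returns to $b$ by another half-turn in the region $|\xi|>2$.
\end{itemize}
We require the polar angle about $o$ to increase strictly except along $\sigma$. Traversing $\gamma$ a total of $q$ times increases this angle by $4\pi q<2\pi k$. In the $k$-fold cover of $V$ branched along $J$, the path $\gamma^q$ therefore lifts to an {\em embedded} arc. This arc crosses the preimage of the region $1\leq|\xi|\leq2$ exactly $k-1$ times, each time along a different lift of $\sigma$.

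Let $\mathcal D\subset S^2$ be a small disk about $y_3$, and let $\widetilde{\mathcal D}$ be the component of $f^{-1}(\mathcal D)$ containing $x_3$. Choose $y_4\in\mathcal D$ off the equator, and a preimage $x_4\in\widetilde{\mathcal D}$. Take a small ball in $\mathcal D\times(\frac32,2)$ centered on the strand $\{y_3\}\times[1,2]$. Identify it with $V$ by an orientation-preserving diffeomorphism that takes the strand to $J$, the horizontal disk through the center to $\Delta$, and a smaller concentric ball to $\{|\xi|\leq2\}$.

Now consider a path in $(\mathcal D-\{y_3\})\times[1,2]$ that rises along $\{y_4\}\times[1,\frac32]$, climbs to $b$, follows $\gamma^q$, and then climbs back to the strand over $y_4$, ending at $(y_4,2)$. Choose the two climbing arcs independently of $k$, with strictly increasing height, so that they miss $\{|\xi|\leq2\}$ and together wind once about $y_3$ in the same sense as $\gamma$. The total winding number is then $2q+1=k$. Hence the lift starting at $(x_4,1)$ ends at $(x_4,2)$, and defines an embedded circle $K'\subset M$. Its image in $A$ is a finite graph $G$ that does not depend on $k$.

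Finally, apply Lemma \ref{band} to the two bands
$$a\times[1.1,1.2]\qquad\text{and}\qquad a'\times[1.3,1.4],$$
using neighborhoods that miss $G$ and $V$. Let $\pi:W\to S^3$ be the resulting $k$-simple map, and let $K\subset M$ be its singular set.

\begin{lem}\label{standard}
The pair $(M,K\cup K')$ is diffeomorphic to $(S^2\times S^1,\{\text{two points}\}\times S^1)$.
\end{lem}

\begin{proof}
The first band surgery turns $\{x_1,x_2\}\times S^1$ into the boundary of the disk $a\times(S^1-(1.1,1.2))$. The union of this disk with the second band is a disk that misses $K'$ and meets $\{x_3\}\times S^1$ in an arc of its boundary. Pushing across it gives an isotopy from $K$ to $\{x_3\}\times S^1$ in the complement of $K'$. The height increases strictly along $K'$, except on one embedded horizontal arc. After tilting that arc, we are left with a closed pure braid on two strands. A loop of M\"obius transformations of $S^2$ straightens any such braid, because the stabilizer of two points is connected.
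\end{proof}

We now put the picture in $A$ into geometric form. By Lemma \ref{band}, the branch set is obtained from a tangle independent of $k$ by inserting $2k-1$ half-twists in each of four fixed ribbons. Compose $\pi$ with a diffeomorphism supported in the interior of $A$, and independent of $k$, chosen so that the identification with $V$ becomes a similarity, the fixed tangle becomes round, and the four ribbons become flat ribbons in disjoint right cylinders $Z_1,\ldots,Z_4$. After a small isotopy of its climbing arcs, the image of $K'$ is also a round path, and $G$ is still independent of $k$. Compose further with diffeomorphisms supported in the $Z_j$ that put the twisted ribbons into the form given by Lemma \ref{cheap}. Call the resulting map $\pi_0$.

We also need a fifth cylinder,
$$Z_0=\{\xi_1^2+\xi_2^2\leq\tfrac9{16},\ -1.8\leq\xi_3\leq-1.1\}\subset V .$$
It lies in the region $1<|\xi|<2$ and misses $G$, and the two legs of $J$ bound a flat ribbon $R$ in it. Let $H$ be the diffeomorphism of $V$ that rotates each sphere $|\xi|=\rho$ about the $\xi_3$-axis, through an angle that increases from $0$ to $2\pi$ as $\rho$ goes from $5/4$ to $7/4$. Then $H^n$ gives $R$ a total of $2n$ half-twists inside $Z_0$, and is the identity near the rest of $J$. Moreover, $H$ fixes $G\cap V$ pointwise. Let $\Phi_n$ be a diffeomorphism supported in $Z_0$ that puts $H^n(R)$ into the form given by Lemma \ref{cheap}. Let $U$ be the component of $\pi_0^{-1}(V)$ that meets $K$; it contains all of $K'\cap\pi_0^{-1}(V)$. For $n\geq1$, define
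$$\pi_n=\begin{cases}\Phi_n\circ H^n\circ\pi_0&\text{on }U,\\ \pi_0&\text{elsewhere.}\end{cases}$$
Each $\pi_n$ defines a branched M\"obius structure on $(M,K\cup K')$ in which $K$ has order $k$, $K'$ has order $1$, and both are round. We write $t_n$ for the twist in this structure.

\begin{lem}\label{count}
For $0\leq n\leq k$, the curves $K$ and $K'$ have disjoint necklaces of $O(k)$ beads in the structure defined by $\pi_n$. Moreover, for any framings $\lambda$ and $\lambda'$,
\begin{equation}\label{gain}
t_n(K,\lambda)=t_0(K,\lambda),\qquad t_n(K',\lambda')=t_0(K',\lambda')\pm(k-1)n,
\end{equation}
where the sign is independent of $n$.
\end{lem}

\begin{proof}
Over $A$, the map $\pi_n$ is a branched covering. Our curves are radial near $\partial A$, and we use their endpoints as subdivision points. Outside the five cylinders, the branch set is independent of $k$ and $n$, so we may cover it by a fixed collection of beads that miss $G$ and the interiors of the cylinders. Inside the cylinders, Lemma \ref{cheap} supplies $O(k)$ more. Lifting all of these beads along the singular set gives a necklace on $K$.

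Fix a thin regular neighborhood of $G$ that misses the cylinders and the fixed beads. Over it, $\pi_n$ is an unbranched covering. Cut $G$, independently of $k$, into arcs of comparable lengths. Make them so short that their beads lie in this neighborhood, and that two beads meet only if they are consecutive along an edge or are both close to the same vertex. The embedded circle $K'$ passes through each vertex of the covering graph at most once, and does so along a $C^1$ path. Only finitely many such passages occur in $G$, so if the arcs are short enough, the beads lifted along $K'$ form a necklace. There are $O(k)$ of them, because $K'$ covers each edge of $G$ at most $k$ times.

Along $K$, the structure changes only over $Z_0$. There, a parallel field has total turning zero relative to the ribbon both before and after the change. Since $\Phi_n\circ H^n$ carries the ribbon and the framing along together, this proves the first equation.

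The image of $K'$ does not change at all. However, the derivative of $H^n$ rotates the normal planes of $\sigma$ through $n$ full turns from one end to the other. Each passage of $K'$ along a lift of $\sigma$ therefore changes its twist by $\pm n$. The handedness of a twist does not depend on the direction of travel, so all $k-1$ passages contribute with the same sign.
\end{proof}

\begin{thm}\label{interval}
There is a constant $C$ with the following property. For every odd $k\geq3$, there is a closed interval $I_k\subset\RR$ of length $k(k-1)$ such that $E(g,w)$ is conformally flat for all $w\in I_k\cap\ZZ$ and all $g\geq Ck$.
\end{thm}

\begin{proof}
Choose a framing $\lambda$ of $K$ with $|t_0(K,\lambda)|\leq1$. By Lemma \ref{standard}, the exterior of $K\cup K'$ is a circle bundle over an annulus, with the meridians as fibers, and $\lambda$ extends to a section. Let $\lambda'$ be the framing of $K'$ given by the other boundary curve of this section. Let $I_k$ be the interval with endpoints $t_0(K',\lambda')$ and $t_k(K',\lambda')$. By \eqref{gain}, it has length $k(k-1)$.

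Given an integer $w\in I_k$, choose $0\leq n\leq k$ with $|t_n(K',\lambda')-w|\leq k$, and start from the necklaces of Lemma \ref{count}. Apply Lemma \ref{tune} to $K$, which has order $k$, with $|\delta|\leq1$. Apply it also to $K'$, which has order $1$, with $|\delta|\leq k$. At the cost of $O(k)$ further beads, we obtain
$$t(K,\lambda)=0,\qquad t(K',\lambda')=w .$$
The framing of $K'$ with twist zero now differs from $\lambda'$ by $\pm w$ fibers. For a suitable $C$, any $g\geq Ck$ can be written as $h+h'$, where $h$ and $h'$ are no smaller than the numbers of beads on $K$ and $K'$. Proposition \ref{surgery} then produces a conformally flat circle bundle over the surface of genus $g$. Its sections over the three pieces match along one torus, and differ by $\pm w$ fibers along the other, so its Euler number is $\pm w$. The sign is immaterial, since $E(g,w)$ and $E(g,-w)$ are diffeomorphic.
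\end{proof}

We can now deduce Theorem \ref{main1}. The case $e=0$ is the example in the introduction. If $0<|e|\leq k(k-1)/2$, then $I_k$ contains at least two multiples of $e$, and hence a non-zero multiple $w=me$. The quotient of $E(g,e)$ by the subgroup of $S^1$ of order $|m|$ is diffeomorphic to $E(g,w)$. Thus, for $g\geq Ck$, the structure provided by Theorem \ref{interval} lifts to $E(g,e)$. When $g\geq3C$, let $k$ be the largest odd integer with $Ck\leq g$. Then $k\geq g/(2C)$, and so $k(k-1)/2\geq k^2/3\geq g^2/(12C^2)$. When $g<3C$, the inequality $|e|\leq g^2/(12C^2)$ forces $e=0$. Theorem \ref{main1} therefore holds with $c=1/(12C^2)$.

\bigskip

We close with some remarks on the scope of this result. Our structures are not quotients of domains in $S^3$, because a meridian of $K$ has trivial holonomy and yet develops onto a circle traversed $k$ times. They therefore do not arise as ideal boundaries of complete hyperbolic disk bundles, and we make no claim about the hyperbolic form of the conjecture. What Theorem \ref{main1} does show is that a proof of that form must use more than the existence of a M\"obius structure at infinity.

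We have made no attempt to estimate $c$, so we do not know the smallest genus in which \eqref{glt} fails. Nor do we know whether quadratic growth is the limit. In our construction, $k$ sheets and $n$ twists cost genus $O(k+n)$ and change the Euler number by about $kn$, but other constructions might be more efficient. In particular, we leave open whether some fixed genus $g\geq2$ admits conformally flat circle bundles of arbitrarily large Euler number.

\end{document}
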